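# Classification testing in any dimension: A finite-sample Wilks theorem for arbitrary hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract**

A classification test assigns an estimand to one of several qualitative classes, or declares the result inconclusive, while limiting the probability of a wrong assignment. We ask what this guarantee costs when the estimand is a vector and the classes are arbitrary. For a normal estimator, the answer depends on a single integer $\kappa$: the largest dimension of a half-ball that lies inside a class except for its center. Chi-square critical values with $r$ degrees of freedom control misclassification for every mean and covariance if and only if $r\ge\kappa$. The dimension, the number of classes, and the size of their curvature play no further role. The same criterion decides the validity of the likelihood ratio test for every closed null hypothesis. It also characterizes when each null distribution is a mixture of null distributions of rank at most $r$, so that the worst-case error of any test can be found in $r$ dimensions. We extend the guarantee to interim analyses and estimated covariances. As one consequence, identifying the largest of any number of ratios requires exactly two degrees of freedom.

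## 1 Introduction

Eggers and Li (2026) propose that researchers partition the parameter space into meaningful classes and then either affirm one class, with error control, or report an inconclusive result. Their framework extends the directional tests of Kaiser (1960) and Jones and Tukey (2000). They work out tests for a scalar estimand with two or three classes, and they offer a simple approximation: affirm a class when a confidence interval fits inside it. They note that finer partitions raise unresolved questions.

Many qualitative conclusions involve several estimates at once. A study may conclude that one program is the most cost-effective of sixteen, or that the effect passing through a set of mediators is negligible. The natural rule is then to affirm a class when an ellipsoid around the estimate fits inside it. How large must the ellipsoid be?

This paper answers that question for every partition, in the worst case over covariance matrices. We attach to each class an integer, its *concavity index*, and show that the largest index is exactly the number of degrees of freedom required. No smoothness or large-sample approximation is involved. Behind this result is a decomposition of the normal distribution that applies to every test, whether or not it uses ellipsoids.

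The results connect three lines of research. The first concerns the likelihood ratio statistic. Wilks (1938), Chernoff (1954), and Drton (2009) give its limit at regular, boundary, and singular points. Perlman (1969) and Kodde and Palm (1986) give its least favorable distribution over covariances for linear inequalities. Andrews and Mikusheva (2016) bound it for smooth manifolds in terms of their maximal curvature. Our criterion covers every closed set and is necessary as well as sufficient.

The second concerns conclusions selected by the data. Efron and Tibshirani (1998) treat this "problem of regions" by bootstrap approximation. Gutmann and Maymin (1987), Hung and Fithian (2019), and Sood (2025) show that unadjusted two-sided tests can verify which means are largest. The classes in that problem have index one. Our theorem says for which other problems such a result holds, and what replaces it when it fails.

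The third is geometric. Our index is a version of the partial convexity studied by Andreotti and Grauert (1962), Słodkowski (1986), and Gromov (1991). Our decomposition is modeled on that of Klartag (2018), who used the stochastic localization of Eldan (2013) to split a Gaussian measure along a complex-analytic set. We characterize the closed real sets that admit such a splitting, by a different proof.

Section 2 explains why the usual ways of counting degrees of freedom fail, and Section 3 outlines the procedure. Section 4 states the main results. Section 5 works through three problems, Section 6 treats combined and partial conclusions, and Section 7 concludes. The Appendix contains all proofs.

## 2 Motivation

There are two familiar ways to size the ellipsoid. One counts *restrictions*. A boundary between two classes is usually defined by one equation, so Wilks's theorem suggests one degree of freedom, or a radius of 1.96 at $\alpha=.05$. The other counts *parameters*, as in Scheffé (1953), and uses a full confidence ellipsoid.

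Consider sixteen programs, each with an estimated benefit and an estimated cost. The question is which program has the highest ratio of benefit to cost. Counting restrictions is unsafe: we show below that its worst-case error rate is at least .098. Counting parameters is safe, but it requires a radius of 6.80.

The right count is two, which gives a radius of 2.45. It is also two for three programs, and for three thousand.

## 3 The Procedure in Outline

1. Choose the classes and a level $\alpha$.
2. Find an upper bound $r$ on the concavity index of every class. Section 5 gives rules for doing so.
3. Given an estimate and its covariance, form the ellipsoid whose squared radius is the $1-\alpha$ quantile of $\chi^2_r$.
4. If the ellipsoid lies in the interior of a class, affirm that class. Otherwise report "inconclusive".

When $r$ is much smaller than the number of parameters, this ellipsoid almost never contains the estimand. The class it identifies is nevertheless wrong with probability at most $\alpha$.

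## 4 A Framework for Arbitrary Classes

### 4.1 Framework Definition

Let $\hat\theta\sim N_d(\theta,\Sigma)$, with $\Sigma$ positive definite and, for now, known. Write $\|v\|_\Sigma^2=v'\Sigma^{-1}v$. For $c>0$, let $G_j(c)=P(\chi^2_j>c)$, with $G_0(c)=0$.

Let $Z\subset\mathbb R^d$ be nonempty and closed, and let $U$ be its complement. Define

$$D_\Sigma(x)=\min_{z\in Z}\|x-z\|_\Sigma .$$

Then $D_\Sigma(\hat\theta)^2$ is the likelihood ratio statistic for the null hypothesis $\theta\in Z$.

**Definition 1** (Concavity index). *A $j$-dimensional* half-ball *centered at $y$ is a set*

$$\{y+Aw:\ w\in\mathbb R^j,\ |w|\le1,\ w_1\ge0\},$$

*where $A$ is linear and injective. It is a $j$-*notch *of an open set $U$ if $y\notin U$ and all its other points belong to $U$. The* concavity index *$\kappa(U)$ is the largest $j$ for which $U$ has a $j$-notch, or zero if $U$ has none.*

A 1-notch is a segment that reaches the boundary from inside, so $\kappa(U)\ge1$ unless $U$ is empty or the whole space. The inside of a disk has no 2-notch. The outside of a disk has one: a half-disk whose straight edge is tangent to the circle.

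### 4.2 Error Control

**Theorem 1.** *Let $Z$ be a nonempty closed set with complement $U$, and let $r\ge1$ be an integer. The following are equivalent.*

*(a) $\kappa(U)\le r$.*

*(b) For every $\theta\in Z$ and every positive semidefinite $\Sigma$, the distribution $N(\theta,\Sigma)$ is a mixture of distributions $N(a,S)$ with*

$$a\in Z,\qquad 0\preceq S\preceq\Sigma,\qquad \operatorname{rank}S\le r .$$

*(c) For every $c>0$, every $\theta\in Z$, and every positive definite $\Sigma$,*

$$P_{\theta,\Sigma}\big(D_\Sigma(\hat\theta)^2>c\big)\le G_r(c).$$

*(d) For some $c>0$, the inequality in (c) holds for all such $\theta$ and $\Sigma$.*

*Moreover, if $\kappa=\kappa(U)\ge1$, then for every $c>0$,*

$$\tfrac12G_{\kappa-1}(c)+\tfrac12G_\kappa(c)\ \le\ \sup_{\theta\in Z,\ \Sigma}P_{\theta,\Sigma}\big(D_\Sigma(\hat\theta)^2>c\big)\ \le\ G_\kappa(c).\tag{1}$$

*For each $1\le\kappa\le d$, each bound in (1) is attained by some $Z$.*

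Now let $\{C_j\}$ be any collection of disjoint classes. The *ellipsoid rule with cutoff $c$* affirms $C_j$ when $\{\eta:\|\eta-\hat\theta\|_\Sigma^2\le c\}$ lies in the interior of $C_j$. A misclassification is the affirmation of a class that does not contain $\theta$. The index of a class is the index of its interior.

**Corollary 1.** *Let $\kappa\ge1$ be the largest index of any class. The supremum over $\theta$ and $\Sigma$ of the misclassification probability lies between the two bounds in (1). In particular, for every $\alpha\in(0,1)$, the $1-\alpha$ quantile of $\chi^2_r$ controls misclassification at level $\alpha$ for all $\theta$ and $\Sigma$ if and only if $r\ge\kappa$.*

The bound applies to all wrong classes together, with no multiplicity correction. For $\kappa=1$ and $\alpha=.05$, the two bounds in (1) correspond to radii of 1.645 and 1.96. These are the 90% and 95% interval rules that Eggers and Li compare. The gap between them is half a degree of freedom, and (1) shows that it is no wider for any other partition.

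### 4.3 Reduction to Low Dimension

Part (b) of Theorem 1 does not refer to a test statistic, so it applies to every rule.

**Corollary 2.** *Suppose the classes are open and have index at most $r$. Fix $\Sigma$ and any measurable classification rule. The supremum of its misclassification probability over all $N(\theta,S)$ with $0\preceq S\preceq\Sigma$ is unchanged if we also require $\operatorname{rank}S\le r$.*

For convex classes, it is therefore enough to check the rule when the estimate varies along a single line. In this sense the scalar setting of Eggers and Li contains the worst case of every convex classification problem.

### 4.4 Interim Analyses and Estimated Covariances

The same $r$ serves when the data are examined repeatedly. Any monitoring boundary that is valid for a sequential $\chi^2_r$ test, such as those of Jennison and Turnbull (1991), is valid for classes of index at most $r$ (Proposition 2).

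When the covariance is estimated, $F$ cutoffs give finite-sample guarantees in normal linear models. The chi-square cutoff remains asymptotically valid for any asymptotically normal estimator, even if the classes change with the sample size (Proposition 3).

## 5 Three Classification Problems

Proposition 1 makes the index easy to find. Convex classes have index at most one, and intersecting classes does not raise the largest index. For a smooth class $\{g>0\}$, the index is one plus the largest number of positive eigenvalues of the Hessian of $g$ along the boundary.

### 5.1 Signs, Rankings, and Magnitudes

Sign patterns, sign-and-magnitude patterns, and rankings of linear effects have convex classes. A radius of 1.96 suffices for each of these partitions in every dimension. The claim that a vector of effects has length below $\delta$ also has index one.

The claim that its length exceeds $\delta$ has index $d$. For that claim, no degree of freedom can be removed from the full confidence ellipsoid. A more specific conclusion can thus require a smaller cutoff than a vague one.

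### 5.2 Indirect Effects

With $p$ mediators, the total indirect effect is $q=\sum_{i=1}^p a_ib_i$, a quadratic form of signature $(p,p)$ in $2p$ parameters. On the surface $q=\delta>0$, its Hessian restricted to the tangent space has $p-1$ positive and $p$ negative eigenvalues. The classes $q>\delta$ and $q<-\delta$ therefore have index $p$, and the class $|q|<\delta$ has index $p+1$. Sign-and-magnitude classification requires exactly $p+1$ degrees of freedom.

### 5.3 The Largest of Many Ratios

Take $K\ge2$ ratios $a_k/b_k$, and let

$$C_j=\{b_k>0\text{ for all }k,\quad a_jb_k-a_kb_j>0\text{ for all }k\ne j\}.$$

The equation $a_jb_k=a_kb_j$ says that a $2\times2$ matrix is singular. Every singular matrix belongs to a linear space of singular matrices of codimension two, namely those sharing one of its null vectors. By Proposition 1, $\kappa(C_j)\le2$.

To see that equality holds, set $(a_1,b_1,a_2,b_2)=(e+t,\,1,\,e,\,1+e)$ and $(a_k,b_k)=(-1,1)$ for $k>2$. Then

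$$a_1b_2-a_2b_1=e^2+t(1+e),$$

which is positive for small $(t,e)\ne0$ with $t\ge0$. This is a 2-notch of $C_1$.

A radius of 2.45 is therefore valid at $\alpha=.05$ for every $K$ and every covariance. By (1), no radius below 2.26 is valid for all covariances. A radius of 1.96 has worst-case error at least $\frac12(.050+.146)=.098$.

## 6 Combining and Narrowing Conclusions

Eggers and Li observe that the conclusions of two calibrated tests cannot always be intersected. With the cutoffs above they can, provided the tests are ordered in advance. Take several partitions whose classes have index at most $r$. Test each at the same $\chi^2_r$ cutoff, and stop at the first inconclusive result. The intersection of the affirmed claims is false with probability at most $\alpha$ (Proposition 4).

A researcher may also decide in advance that a shortlist of $k$ classes would be informative. For a polyhedral partition, she can use the $\chi^2_k$ cutoff and report the classes that the ellipsoid meets, whenever there are at most $k$ of them. The probability of reporting a list that omits the true class is at most $\alpha$, however many classes there are (Proposition 5).

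## 7 Discussion and Conclusion

If a chi-square cutoff must work for every covariance matrix, its degrees of freedom are set by the number of directions in which a class can wrap around a point outside it. That number can be found before any data are collected, so it can be registered along with the classes.

Three limits should be noted. First, the necessity statement is a worst case over covariances. For a particular $\Sigma$, a smaller cutoff or a rule of another shape may be valid and more powerful. Second, the index determines the degrees of freedom exactly, but it does not determine where the worst-case error falls between the bounds in (1). Third, with a completely unknown covariance, our finite-sample cutoff needs at least $d$ residual degrees of freedom, and we do not claim that it is sharp.

# Appendix

## A Propositions and Proofs

Throughout, $\xi$ is standard normal in $\mathbb R^d$ and $\zeta$ is standard normal in $\mathbb R^r$. A notch contains notches of every smaller positive dimension, so $\kappa(U)\le r$ means that $U$ has no $(r+1)$-notch. We use the following observation three times.

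**Lemma 1.** *Let $g$ be $C^2$ near $x$. Suppose that either*

*(i) $\nabla^2g(x)$ is positive definite on a $j$-dimensional subspace $E$, or*

*(ii) $\nabla g(x)\ne0$ and $\nabla^2g(x)$ is positive definite on a $(j-1)$-dimensional subspace $E$ orthogonal to $\nabla g(x)$.*

*Then there is a $j$-dimensional half-ball centered at $x$ on which $g>g(x)$ except at $x$.*

*Proof.* In case (i), take a closed half-space of $E$ on which $\nabla g(x)'w\ge0$, and apply Taylor's formula. In case (ii), let $n$ be the unit vector along $\nabla g(x)$. There are $\lambda,M>0$ such that, for $t\ge0$ and $e\in E$,

$$g(x+tn+e)-g(x)\ge|\nabla g(x)|\,t+\lambda|e|^2-Mt(t+|e|)-o(t^2+|e|^2).$$

The right side is positive for small $(t,e)\ne0$. □

### A.1 Proof of Theorem 1

We proceed in five steps. In the first two, assume (a), fix $\theta\in Z$ and $\Sigma\succeq0$, and let

$$\mathcal S=\{(a,S):a\in Z,\ 0\preceq S\preceq\Sigma,\ \operatorname{rank}S\le r\},\qquad V_f(a,S)=Ef(a+S^{1/2}\xi).$$

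**Step 1.** We show that every smooth, compactly supported $f$ satisfies

$$V_f(\theta,\Sigma)\le\sup_{\mathcal S}V_f.\tag{2}$$

Write $V=V_f$. This function is smooth in $a$. It and its derivatives in $a$ are bounded and jointly continuous in $(a,S)$. For $\varepsilon>0$, the function

$$J(a,S)=V(a,S)-\varepsilon|a|^2-2\varepsilon\operatorname{tr}S$$

attains its maximum over $Z\times\{0\preceq S\preceq\Sigma\}$. Let $(a,S)$ be a maximizer. We claim that $\operatorname{rank}S\le r$.

Suppose instead that $\operatorname{rank}S\ge r+1$, and put $g(x)=V(x,S)-\varepsilon|x|^2$. By maximality, every $x$ with $g(x)>g(a)$ belongs to $U$. If $\nabla^2g(a)$ were positive definite on the range of $S$, Lemma 1(i) would give an $(r+1)$-notch of $U$ at $a$. Hence the range of $S$ contains a unit vector $w$ with

$$w'\nabla_a^2V(a,S)\,w\le2\varepsilon.$$

Because $w$ is in the range of $S$, the matrix $S_\delta=S-\delta ww'$ is positive semidefinite for small $\delta>0$. For a scalar standard normal $N$ we have $V(a,S)=E\,V(a+\sqrt\delta Nw,S_\delta)$. Taylor's formula and continuity give

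$$V(a,S)=V(a,S_\delta)+\tfrac\delta2\,w'\nabla_a^2V(a,S)\,w+o(\delta).$$

It follows that

$$J(a,S_\delta)-J(a,S)\ge-\varepsilon\delta+2\varepsilon\delta+o(\delta)>0$$

for small $\delta$. This contradicts maximality and proves the claim.

Thus $J(\theta,\Sigma)\le J(a,S)\le\sup_{\mathcal S}V$. Letting $\varepsilon\to0$ gives (2).

**Step 2.** We deduce (b).

The set $\mathcal S$ is closed, hence locally compact. Since $S$ ranges over a bounded set, $f\mapsto V_f$ is a bounded linear map from $C_0(\mathbb R^d)$ to $C_0(\mathcal S)$. The positive measures $\mu$ on $\mathcal S$ of mass at most one form a weak-\* compact convex set. So do their images under the adjoint map, which are the mixtures $\int N(a,S)\,d\mu$.

Suppose $N(\theta,\Sigma)$ is not one of these mixtures. The separation theorem then gives $f\in C_0(\mathbb R^d)$ with $V_f(\theta,\Sigma)>\sup_{\mathcal S}V_f$. By uniform approximation, $f$ can be taken smooth and compactly supported. This contradicts (2). Hence $N(\theta,\Sigma)=\int N(a,S)\,d\mu$ for some $\mu$, and comparing total masses shows that $\mu$ is a probability measure.

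**Step 3.** We show that (b) implies (c).

Under a component $N(a,S)$ of the mixture, $a\in Z$ gives

$$D_\Sigma(a+S^{1/2}\xi)^2\le\xi'S^{1/2}\Sigma^{-1}S^{1/2}\xi.$$

The matrix on the right has rank at most $r$ and eigenvalues in $[0,1]$. The right side is therefore stochastically dominated by $\chi^2_r$. Averaging over the mixture gives (c). Clearly (c) implies (d).

**Step 4.** We prove the lower bound in (1).

The problem is invariant under invertible affine maps. We may therefore use coordinates $(t,e,v)\in\mathbb R\times\mathbb R^{\kappa-1}\times\mathbb R^{d-\kappa}$ in which

$$\{t\ge0,\ t^2+|e|^2\le1,\ v=0\}\tag{3}$$

is a notch of $U$ centered at $0$. Let

$$Z_\infty=\{t\le0,\ e=0\},\qquad K_n=\{x:|x|\le n,\ \operatorname{dist}(x,Z_\infty)\ge1/n\},$$

and consider the map $L_n(t,e,v)=(\eta t,\ e/(2n),\ \beta v)$. We choose $\eta,\beta>0$ so that $L_nK_n\subset U$.

First take $\beta=0$ and $0<\eta\le1/(2n)$. A point of $K_n$ with $t\ge0$ maps to a point of (3) other than its center, hence into $U$. A point of $K_n$ with $t<0$ has $1/n\le|e|\le n$. It maps to within $\eta n$ of the compact set

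$$\{(0,e/(2n),0):1/n\le|e|\le n\}\subset U.$$

So $L_nK_n\subset U$ for small $\eta$. Since $K_n$ is compact, this remains true for small $\beta>0$.

Now take $\theta=0$ and $\Sigma=L_nL_n'$, so that $\hat\theta=L_n\xi$. The set $L_n^{-1}Z$ misses $K_n$, and therefore

$$D_\Sigma(\hat\theta)=\operatorname{dist}(\xi,L_n^{-1}Z)\ge\min\{n-|\xi|,\ \operatorname{dist}(\xi,Z_\infty)-1/n\}.$$

We also have

$$\operatorname{dist}(\xi,Z_\infty)^2=\max(\xi_1,0)^2+\xi_2^2+\dots+\xi_\kappa^2,$$

which is an equal mixture of $\chi^2_{\kappa-1}$ and $\chi^2_\kappa$. Letting $n\to\infty$ and applying Fatou's lemma gives the lower bound.

**Step 5.** We complete the proof.

If $\kappa\ge r+1$, the lower bound is at least $\frac12G_r(c)+\frac12G_{r+1}(c)>G_r(c)$. Thus (d) implies (a). The upper bound in (1) is (c) with $r=\kappa$.

Finally, the complements of $\{t=0,e=0\}$ and of $Z_\infty$ both have (3) as a notch. By Proposition 1(iii) below, both have index $\kappa$. For either set, $D_\Sigma$ is a Mahalanobis distance in the $\kappa$ coordinates $(t,e)$. For the first it is the distance to a point, which attains the upper bound. For the second it is the distance to a ray. This is at most the distance to the sub-ray starting at the true mean, with equality at the endpoint, so it attains the lower bound. □

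### A.2 Proposition (Computing the Index)

**Proposition 1.** *All sets $U$ and $U_i$ below are open.*

*(i) The index of a finite intersection of sets $U_i$, or of a union of disjoint sets $U_i$, is at most $\max_i\kappa(U_i)$.*

*(ii) For any affine map $T$, $\kappa(T^{-1}U)\le\kappa(U)$.*

*(iii) If every boundary point of $U$ lies on an affine subspace of codimension at most $r$ that misses $U$, then $\kappa(U)\le r$. In particular, convex sets have index at most one.*

*(iv) Let $U=\{g>0\}$, where $g$ is $C^2$ and $\nabla g\ne0$ on the nonempty set $\{g=0\}$. Let $p$ be the largest number of positive eigenvalues of $\nabla^2g$ restricted to a tangent space of $\{g=0\}$. Then $\kappa(U)=p+1$.*

*Proof.* (i) The center of a notch of the intersection lies outside some $U_i$, so it is a notch of that $U_i$. A notch with its center removed is connected, so a notch of a disjoint union is a notch of one member.

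(ii) Consider a notch of $T^{-1}U$. If $T$ were not injective on its affine span, some other point of the notch would have the same image as its center, which is impossible. So $T$ maps it to a notch of $U$ of the same dimension.

(iii) The center of a notch is a boundary point. The span of an $(r+1)$-notch would meet the given subspace in at least a line through the center. One half of that line starts inside the notch, a contradiction. For convex sets, use a supporting hyperplane.

(iv) Lemma 1(ii) gives $\kappa(U)\ge p+1$. For the reverse inequality, write $\kappa=\kappa(U)$ and $Z=\{g\le0\}$, and choose coordinates in which (3) is a notch. By compactness, there is $\eta\in(0,1)$ such that every point of $Z$ on the unit sphere has $t\le-\eta$ or $|v|\ge\eta$. The function

$$h(t,e,v)=t+\tfrac\eta2|e|^2-3\eta^{-2}|v|^2$$

is negative at all such points and is zero at $0\in Z$. Its maximum over the part of $Z$ in the closed unit ball is thus attained at a point $y=(t_0,e_0,v_0)$ of the open ball.

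Since $\nabla h\ne0$, we have $g(y)=0$. The first- and second-order conditions give $\nabla h(y)=\lambda\nabla g(y)$ with $\lambda>0$, and $\nabla^2h\preceq\lambda\nabla^2g(y)$ on the tangent space. The tangent vectors $(-\eta e_0'e,\ e,\ 0)$ form a space of dimension $\kappa-1$ on which $\nabla^2h$ is positive definite. Hence $p\ge\kappa-1$. □

### A.3 Proofs of Corollaries 1 and 2

Fix $\theta$, and let $U$ be the union of the interiors of the classes that do not contain $\theta$. Its complement $Z$ contains $\theta$. By Proposition 1(i), $\kappa(U)$ is at most the largest index of a class.

*Corollary 1.* A misclassification places the ellipsoid inside $U$, so that $D_\Sigma(\hat\theta)^2>c$. Theorem 1 gives the upper bound.

For the lower bound, apply (1) to the interior of a class $C_j$ of index $\kappa$. It gives means outside that interior, and covariances, at which the probability of affirming $C_j$ comes arbitrarily close to the lower bound or exceeds it. Each such mean lies in the closure of the complement of $C_j$. The probability of affirming $C_j$ is continuous in the mean, so the same bound holds over means outside $C_j$. The final assertion follows as in Step 5. □

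*Corollary 2.* Apply Theorem 1(b) to $N(\theta,S)$. Each component has rank at most $r$, covariance at most $\Sigma$, and mean in $Z$. Because the classes are open, any affirmation that is wrong at $\theta$ is also wrong at that mean. The error probability at $N(\theta,S)$ is therefore at most an average of the error probabilities at the components. □

### A.4 Proposition (Interim Analyses)

**Proposition 2.** *Suppose all classes have index at most $r$. Let the estimate at information time $t$ be $\hat\theta_t=\theta+\Sigma^{1/2}B_t/t$, where $B$ is a $d$-dimensional Brownian motion. At fixed times $t_1,\dots,t_m>0$, apply the ellipsoid rule with covariance $\Sigma/t_i$ and cutoff $c_i$. If $W$ is an $r$-dimensional Brownian motion, then*

$$P(\text{misclassification at some }t_i)\le P\big(|W_{t_i}|^2/t_i>c_i\text{ for some }i\big).$$

*Proof.* Take $\Sigma=I$ without loss of generality. Let $U$ and $Z$ be as in Section A.3, and write $D=D_I$. Let $e_1$ be a unit vector in $\mathbb R^r$.

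**Step 1.** We show that, for all $x$ and $s>0$,

$$D(x+\sqrt s\,\xi)\ \text{ is stochastically dominated by }\ |D(x)e_1+\sqrt s\,\zeta|.\tag{4}$$

The argument moves a test function to the nearest point of $Z$, a device from the theory of geometric flows (Ambrosio and Soner 1996).

Let $\psi$ be smooth and nondecreasing, with compactly supported derivative. Define

$$v(s,x)=E\psi\big(D(x+\sqrt s\,\xi)^2\big),\qquad u(s,\rho)=E\psi\big(|\rho e_1+\sqrt s\,\zeta|^2\big).$$

Both are bounded, continuous for $s\ge0$, and smooth for $s>0$, and $2v_s=\Delta v$. The function $u$ is even in $\rho$ and nondecreasing for $\rho\ge0$. It satisfies

$$2u_s=u_{\rho\rho}+(r-1)u_\rho/\rho\quad(\rho>0),\qquad 2u_s=r\,u_{\rho\rho}\quad(\rho=0).$$

It suffices to prove $v(s,x)\le u(s,D(x))$. If this fails at some time $T$, then for small $\varepsilon>0$ the function

$$v(s,x)-u(s,D(x))-\varepsilon|x|^2-\varepsilon(d+1)s$$

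attains a positive maximum over $[0,T]\times\mathbb R^d$, at a point $(s,x)$ with $s>0$. Put $\rho=D(x)$ and $g=v(s,\cdot)-\varepsilon|\cdot|^2$. The time derivative at the maximum is nonnegative, which gives

$$\Delta g(x)\ge2u_s(s,\rho)+2\varepsilon.\tag{5}$$

Let $y\in Z$ be a nearest point to $x$. Maximality in space gives, for all $w$,

$$g(x+w)-g(x)\le u(s,D(x+w))-u(s,\rho)\le u(s,|x+w-y|)-u(s,\rho).\tag{6}$$

If $g(x+w)>g(x)$, the first inequality forces $D(x+w)>\rho$. Then $y+w\in U$, since $y+w$ is at distance $\rho$ from $x+w$. An $(r+1)$-dimensional half-ball supplied by Lemma 1 at $x$ would therefore translate to an $(r+1)$-notch at $y$, so there is none.

*Case $\rho>0$.* Let $n=(x-y)/\rho$. The outer terms of (6) agree at $w=0$, so

$$\nabla g(x)=u_\rho n,\qquad\nabla^2g(x)\preceq u_{\rho\rho}\,nn'+(u_\rho/\rho)(I-nn').$$

If $\nabla^2g(x)$ restricted to $n^\perp$ had $r$ positive eigenvalues, then $u_\rho>0$ and Lemma 1(ii) would apply with $j=r+1$. So it has at most $r-1$, each at most $u_\rho/\rho$. Hence $\Delta g(x)\le u_{\rho\rho}+(r-1)u_\rho/\rho=2u_s$.

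*Case $\rho=0$.* Now (6) gives $\nabla^2g(x)\preceq u_{\rho\rho}I$, where $u_{\rho\rho}\ge0$. By Lemma 1(i) there are at most $r$ positive eigenvalues. Hence $\Delta g(x)\le r\,u_{\rho\rho}=2u_s$.

Both cases contradict (5). This proves (4).

**Step 2.** We apply (4) in reversed time.

As a function of $s=1/t$, the estimate is a Brownian motion started at $\theta$. Relabel the looks so that $s_i=1/t_i$ increases. Put $b_i=\sqrt{c_is_i}$, $s_0=0$, and $b_0=\infty$. An error at look $i$ requires $D>b_i$.

Define $h_m(\rho)=1\{\rho>b_m\}$. For $i<m$, set $h_i(\rho)=1$ if $\rho>b_i$, and otherwise set

$$h_i(\rho)=E\,h_{i+1}\big(|\rho e_1+\sqrt{s_{i+1}-s_i}\,\zeta|\big).$$

Each $h_i$ is nondecreasing. By (4), the Markov property, and backward induction, the probability of a crossing at look $i$ or later, given position $x$ at time $s_i$, is at most $h_i(D(x))$. Since $D(\theta)=0$, the total probability is at most $h_0(0)$. By time inversion of $W$, this is the stated bound. □

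### A.5 Proposition (Estimated Covariances)

**Proposition 3.** *Suppose all classes have index at most $r$, and apply the ellipsoid rule with an estimate $\hat\Sigma$. In (i) and (ii), let $\hat\Sigma$ be independent of $\hat\theta$.*

*(i) Suppose $\Sigma=\sigma^2V$ with $V$ known, $\hat\Sigma=\hat\sigma^2V$, and $\nu\hat\sigma^2/\sigma^2\sim\chi^2_\nu$. The cutoff $rF_{r,\nu;1-\alpha}$ gives misclassification probability at most $\alpha$.*

*(ii) Suppose $\nu\hat\Sigma$ is Wishart with scale $\Sigma$ and $\nu\ge d$ degrees of freedom. The same holds for the cutoff $\frac{\nu r}{\nu-d+1}F_{r,\nu-d+1;1-\alpha}$.*

*(iii) Fix $d$. Suppose $\Sigma_n^{-1/2}(\hat\theta_n-\theta_n)\Rightarrow N(0,I)$ and $\Sigma_n^{-1/2}\hat\Sigma_n\Sigma_n^{-1/2}\to I$ in probability. With cutoff $c$, the misclassification probability has limit superior at most $G_r(c)$, even if the classes depend on $n$.*

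*Proof.* Take $Z$ as in Section A.3.

(i) We have $D_{\hat\Sigma}^2=D_\Sigma^2\,\sigma^2/\hat\sigma^2$. Apply Theorem 1(c) and independence.

(ii) Condition on $\hat\theta$, and let $w$ be its difference from a $\Sigma$-nearest point of $Z$. Then $D^2_{\hat\Sigma}\le w'\hat\Sigma^{-1}w$. For fixed $w\ne0$, the ratio $\nu\,w'\Sigma^{-1}w/w'\hat\Sigma^{-1}w$ is $\chi^2_{\nu-d+1}$ (Muirhead 1982, Theorem 3.2.12). So $D_{\hat\Sigma}^2$ is stochastically dominated by $\nu\chi^2_r/\chi^2_{\nu-d+1}$, with independent numerator and denominator.

(iii) Let $\xi_n$ be the standardized estimation error, and put $f_n(x)=D_{\Sigma_n}(\theta_n+\Sigma_n^{1/2}x)$. Each $f_n$ is 1-Lipschitz. For small $\varepsilon>0$, the error probability is at most $P(f_n(\xi_n)>(1-\varepsilon)\sqrt c)+o(1)$. Choose versions with $\xi_n\to\xi$ almost surely. The bound is then at most

$$P\big(f_n(\xi)>(1-2\varepsilon)\sqrt c\big)+o(1)\le G_r\big((1-2\varepsilon)^2c\big)+o(1).$$

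Let $n\to\infty$ and then $\varepsilon\to0$. □

### A.6 Proposition (Combined Conclusions)

**Proposition 4.** *Take finitely many partitions whose classes have index at most $r$. Apply the ellipsoid rule with cutoff $c$ to them in a fixed order, stopping at the first inconclusive result. The probability of any false affirmation is at most $G_r(c)$.*

*Proof.* Let $T_i$ be the interior of the true class in partition $i$. If the first false affirmation is a class $C$ of partition $i$, the ellipsoid lies in $T_1\cap\dots\cap T_{i-1}\cap\operatorname{int}C$. As $i$ and the false class $C$ vary, these open sets are disjoint and none contains $\theta$. Their union has index at most $r$ by Proposition 1(i). Apply Theorem 1(c). □

### A.7 Proposition (Shortlists)

**Proposition 5.** *Let finitely many closed $d$-dimensional convex polyhedra cover $\mathbb R^d$ and meet face to face. Fix a cell $P_0$ containing $\theta$ and an integer $k\ge1$. The probability that the ellipsoid with cutoff $c$ meets at most $k$ cells and misses $P_0$ is at most $G_k(c)$.*

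*Proof.* Let $Z$ be the union of $P_0$ and all faces of codimension at least $k$.

A face of codimension $j\ge1$ belongs to at least $j+1$ cells. To see this, take the quotient by its directions. The tangent cones of the cells containing it become pointed cones covering $\mathbb R^j$. Each lies in an open half-space apart from its vertex, and $j$ open half-spaces cannot cover $\mathbb R^j\setminus\{0\}$. The event in the proposition therefore implies that the ellipsoid misses $Z$. By Theorem 1, it suffices to show that the complement of $Z$ has no $(k+1)$-notch.

Suppose it has one. Place its center at the origin, and let $L$ be its span. The smallest face containing the origin lies in $Z$. Its span meets $L$ only at the origin, since otherwise the notch would contain a second point of $Z$. The tangent cones of the cells at the origin therefore cut $L$ into pointed cones.

These cones cover $L$, so one of them has an extreme ray $R$ that points into the notch. Let $F$ be the smallest face of the corresponding cell whose tangent cone contains $R$. That cone meets $L$ exactly in $R$, and its relative interior meets $L$. Hence

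$$1=\dim R\ge(k+1)-\operatorname{codim}F.$$

So $F$ has codimension at least $k$, and an initial segment of $R$ lies in $Z$. This contradicts the definition of a notch. □
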